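# Cycles through independent edges at Dirac's bound: a proof of the Lovász–Woodall conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lovász (1974) and Woodall (1977) conjectured that any $k$ independent edges of a $k$-connected graph lie on a common cycle, unless $k$ is odd and the edges form an edge cut. The conjecture has been verified for $k\le 5$, and Häggkvist and Thomassen showed in 1982 that connectivity $k+1$ always suffices.

We prove the conjecture for all $k$. The proof needs only a local hypothesis, which is essentially Dirac's degree bound for the $2k$ endpoints, with neighbors replaced by disjoint paths. It combines a closure operation for this notion of degree with a counting argument carried out by linear algebra in characteristic two.

## 1 Introduction

A basic question about connectivity is which parts of a graph can be visited by a single cycle. Dirac [6] proved that in a $k$-connected graph ($k\ge2$) any $k$ vertices lie on a cycle. For edges there is a parity obstruction, since a cycle crosses every edge cut an even number of times. Lovász [17] and Woodall [23] conjectured that, for $k$ independent edges in a $k$-connected graph, there is no other obstruction. In this paper we prove their conjecture.

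Our use of a closure follows the approach of Jansen, Kozma, and Nederlof [13] to Hamiltonicity near Dirac's degree bound $n/2$ [5]. They saturate the graph with the Bondy–Chvátal closure [3], use a matching to select the connections that matter, and reroute along its alternating paths.

The Lovász–Woodall conjecture becomes a problem of this kind if we look only at the $2k$ endpoints of the given edges, which we call *terminals*. Each terminal is joined to $k$ others, that is, to half of all terminals, by a fan of paths. If the graph has no further vertices, this is Dirac's condition. In general the fans of different terminals collide, so their paths cannot be treated as edges. The proof overcomes this in two stages.

First, we eliminate the non-terminals from a weighted adjacency matrix over a field of characteristic two, where colliding paths cancel. The neighborhood of a terminal becomes a vector space, and its degree becomes a dimension. A symmetry between the two ends of a prescribed edge supplies one extra dimension. This is enough for a Dirac-type count, which gives a cycle through all but one of the edges that avoids both ends of the missing edge.

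Second, we saturate the graph, using a closure lemma in which fans replace degrees. An alternating-path argument then determines how the missing edge is attached to the cycle. We exchange the missing edge with edges of the cycle and compare the attachments. Only the odd cut survives this comparison.

### 1.1 Statement of results

Our main result is the following.

**Theorem 1.1.** *Let $k\ge2$, and let $L$ be a set of $k$ independent edges in a $k$-connected graph $G$. Then $G$ has a cycle containing $L$, unless $k$ is odd and $L$ is an edge cut of $G$.*

We derive it from a stronger statement. Let $T$ be the set of terminals, and let $N(v)$ be the neighborhood of $v$ in $G-L$. For $e=ab\in L$ and a set $Z$ of vertices of $G-a-b$, let $\rho_e(Z)$ be the maximum number of vertex-disjoint paths from $Z$ to $T\setminus\{a,b\}$ in $G-a-b$. Paths with a single vertex are allowed. Our hypothesis is that every $e=ab\in L$ satisfies

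$$\rho_e(N(a))\ge k-1,\qquad \rho_e(N(b))\ge k-1,\qquad \rho_e(N(a)\cup N(b))\ge k. \tag{F}$$

When $L$ is a perfect matching, the first two inequalities say that $G$ has minimum degree at least $n/2$.

**Theorem 1.2.** *Let $L$ be a set of $k\ge2$ independent edges in a graph $G$, and assume (F). Then no cycle contains $L$ if and only if $k$ is odd and the edges of $L$ can be written as $a_1b_1,\dots,a_kb_k$ so that no path of $G-L$ without inner terminals joins $a_i$ to $b_j$ with $i\neq j$.*

*Proof of Theorem 1.1 from Theorem 1.2.* Suppose that (F) fails for $ab$. By Menger's theorem, at most $k-1$ vertices then separate $a$ or $b$ from one of the other $2k-2$ terminals. So (F) holds.

If no cycle contains $L$, take the labeling of Theorem 1.2, and note that $k\ge3$. Suppose that $G-L$ has a path from $\{a_1,\dots,a_k\}$ to $\{b_1,\dots,b_k\}$. A shortest one joins some $a_i$ to $b_i$ through a component of $G-T$. By 3-connectivity this component has a third neighbor in $T$, which gives a forbidden path. Hence $L$ is exactly the set of edges leaving the set of vertices reachable from $\{a_1,\dots,a_k\}$ in $G-L$. ∎

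The verification of (F) used only the connectivity between terminals, so we also obtain the following.

**Corollary 1.3.** *If $k$ is even and any two terminals are joined by $k$ internally disjoint paths, then some cycle contains $L$.*

The first stage of the proof gives a statement without exceptions.

**Theorem 1.4.** *If $k\ge3$ and (F) holds, then $G$ has a cycle containing $L$, or there is an edge $ab\in L$ such that $G-a-b$ has a cycle containing $L\setminus\{ab\}$.*

Neither the connectivity in Theorem 1.1 nor the last bound in (F) can be lowered. Join a clique on $k-1$ vertices to all ends of $k$ independent edges. This graph is $(k-1)$-connected, and all three quantities in (F) equal $k-1$. No cycle contains the $k$ edges, since deleting the clique leaves them in $k$ different components.

### 1.2 Related work

The case $k=3$ of the conjecture is due to Lovász, the case $k=4$ to Erdős and Győri [8] and to Lomonosov [16], and the case $k=5$ to Sanders [19]. For general $k$, Woodall [23] showed that connectivity $2k-2$ suffices. Thomassen [20] lowered this to about $3k/2$, and Häggkvist and Thomassen [11] to $k+1$.

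Under the conjectured hypothesis, Kawarabayashi [14] proved that $L$ is covered by one cycle or by two disjoint cycles. He presented this as the first step of a proof of the full conjecture. To our knowledge the remaining steps have not been published, and we know of no other proof.

There is a parallel line of work on degree conditions. Häggkvist [10] and Berman [1] showed that every matching lies on a cycle if non-adjacent vertices have degree sum at least $n+1$. Jackson and Wormald [12] determined the exceptions for degree sum $n$.

Several of our tools are borrowed. The use of a closure follows [13], although we use none of the theorems proved there. Cancellation in characteristic two was applied to cycles through specified elements by Björklund, Husfeldt, and Taslaman [2], and Lemma 2.2 is essentially the determinant formulation of Wahlström [21]. Lemma 2.3 is a variant of Lindström's representation of linkages [15]. Lemma 2.5 is a version of Woodall's hopping lemma [22, 23], which is also central to [11, 14]. The pivot sets of Section 3 are optimal bases of valuated matroids [7], and the count there adapts the classical longest-cycle proof of Dirac's theorem for digraphs (see [18]). We prove each of these tools in the form we need.

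## 2 Preliminaries

Graphs are finite and simple. The *partner* $s'$ of a terminal $s$ is the other end of its edge in $L$. Let $W=V(G)\setminus T$. For $S\subseteq L$ with $|S|\ge2$, an *$S$-cycle* is a cycle that contains $S$ and no terminals other than the ends of $S$. Deleting the edges of $S$ from it leaves $|S|$ paths, its *segments*. Each segment has at least two vertices.

We use Menger's theorem in two forms (see [4]).

**Lemma 2.1 (Menger).** *The maximum number of disjoint paths between two vertex sets equals the minimum size of a set meeting all paths between them. If $v\notin Z$ has a path to $Z$, and no vertex other than $v$ lies on all such paths, then there are two paths from $v$ to $Z$ that share only $v$.*

Let $\mathbb K$ be the field of Puiseux series over $\mathbb F_2$. It has characteristic two and a multiplicative absolute value whose nonzero values are dense in the positive reals. This absolute value satisfies $|x+y|\le\max(|x|,|y|)$, with equality if $|x|\ne|y|$.

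A *weighting* is a symmetric matrix $A$ over $\mathbb K$, indexed by $V(G)$, such that $A[W]$ is invertible and $A_{uv}=0$ unless $u=v$ or $uv\in E(G)\setminus L$. A property holds for *generic* weightings if it holds outside the zero set of a nonzero polynomial in the entries. Finitely many such properties can be achieved simultaneously by an arbitrarily small perturbation of any weighting.

Eliminating the non-terminals gives the symmetric matrix
$$M(A)=A[T]+A[T,W]\,A[W]^{-1}A[W,T].$$
For $v\in W$ let $u_v\in\mathbb K^T$ be row $v$ of $A[W]^{-1}A[W,T]$, and for $v\in T$ let $u_v$ be the unit vector at $v$. For distinct terminals $s,t$ we have
$$M(A)_{st}=\sum_{v\in N(s)}A_{sv}\,u_v(t). \tag{1}$$
The values $u_v(t)$ in (1) do not depend on the weights at $s$. Changing these weights affects only row and column $s$ of $M(A)$.

For a symmetric matrix $M$ indexed by $T$, and $S\subseteq L$ with $|S|\ge2$, put
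$$f_S(M)=\sum_\mu\ \prod_{st\in\mu}M_{st},$$
where $\mu$ ranges over the pairings of the ends of $S$ that form a single cycle together with $S$. Only entries $M_{st}$ with $t\notin\{s,s'\}$ occur here. We call such pairs $st$ *admissible*.

**Lemma 2.2.** *If $G$ has no $S$-cycle, then $f_S(M(A))=0$ for every weighting $A$. Otherwise $f_S(M(A))\ne0$ for generic $A$.*

*Proof.* Let $O$ range over the sets that contain one end of each edge of $S$, with the choice fixed on one edge. Let $\bar O$ be the set of the other ends. A pairing that forms $r$ cycles with $S$ occurs in $\det M[O,\bar O]$ for exactly $2^{r-1}$ sets $O$. Hence $f_S(M)=\sum_O\det M[O,\bar O]$.

For $M=M(A)$, the Schur complement formula gives
$$\det M[O,\bar O]\,\det A[W]=\det A[O\cup W,\bar O\cup W].$$
A term of the last determinant consists of disjoint paths from $O$ to $\bar O$ through $W$, together with a permutation of the unused vertices of $W$. Again, a path system that forms $r$ cycles with $S$ occurs for $2^{r-1}$ sets $O$. Therefore
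$$f_S(M(A))\,\det A[W]=\sum_{S\text{-cycles }C}\ \det A[W\setminus V(C)]\prod_{uv\in E(C)\setminus S}A_{uv}.$$
If an $S$-cycle exists, the right side is a nonzero polynomial, as we see by keeping only the diagonal and the edges of that cycle. ∎

**Lemma 2.3.** *Let $e=ab\in L$ and $Z\subseteq V(G-a-b)$. For generic weightings, the vectors $u_v$ with $v\in Z$, restricted to $T\setminus\{a,b\}$, have rank $\rho_e(Z)$.*

*Proof.* Take $\rho_e(Z)$ disjoint paths, each stopped at its first terminal. Give generic weights to their edges and to the diagonal, and weight zero to everything else. If one of the paths runs from $v$ to $t$, then $u_v$ is a nonzero multiple of $u_t$. So some minor of order $\rho_e(Z)$ is not identically zero.

For the upper bound, let $X$ be a set of $\rho_e(Z)$ vertices meeting all paths from $Z$ to $T\setminus\{a,b\}$ in $G-a-b$. Let $U\subseteq W$ be the set of vertices reachable from $Z\setminus X$ in $G-a-b-X$. For $v\in U$ we have $\sum_wA_{vw}u_w=0$. Generically $A[U]$ is invertible, so these equations express every $u_v$ with $v\in U$ by the vectors $u_w$ with $w\in X\cup\{a,b\}$. The restrictions of $u_a$ and $u_b$ are zero. ∎

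These two lemmas give our replacement for the Bondy–Chvátal closure.

**Lemma 2.4 (Closure).** *Let $e=ab\in L$ and $v\notin\{a,b\}$, and suppose that $\rho_e(N(a)\cup\{v\})=\rho_e(N(a))$. If $G+av$ has an $L$-cycle, then so does $G$.*

*Proof.* Take a generic weighting of $G+av$, so that $f_L\ne0$. By Lemma 2.3, the restriction of $u_v$ to $T\setminus\{a,b\}$ is a combination of the restrictions of the $u_w$ with $w\in N(a)$. By (1), we can give $av$ weight zero and adjust the other weights at $a$ without changing any admissible entry. Now apply Lemma 2.2 to $G$. ∎

Finally, we need a hopping lemma. Let $e=ab\in L$, and let $C$ be an $(L\setminus\{e\})$-cycle. A vertex is *outer* if it is not in $V(C)\cup\{a,b\}$. A *route* from a set $Z$ to a segment $P$ is a path that starts in $Z$, ends on $P$, and has only outer vertices apart from its last one. A single vertex of $Z\cap P$ is a route.

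**Lemma 2.5 (Hopping).** *Suppose that $G$ has no $L$-cycle. There are sets $X\supseteq N(a)$ and $Y\supseteq N(b)$ in $G-a-b$, and two disjoint families of segments, said to be claimed for $a$ and for $b$, with the following properties.*

1. *Let $P$ be claimed for $a$. Then $|X\cap P|\ge2$, every route from $X$ to $P$ lies in $X$, and there is no route from $Y$ to $P$. Every vertex strictly between two vertices of $X$ on $P$ has all its neighbors in $X\cup\{a,b\}$.*
2. *The same holds for $b$, with $X$ and $Y$ exchanged.*
3. *No unclaimed segment has two disjoint routes from $X\cup Y$.*

*Proof.* Start with $X=N(a)$ and $Y=N(b)$. Repeat the following steps, and their counterparts for $b$ and $Y$, as long as possible.

- *Claim* for $a$ an unclaimed segment that has two disjoint routes from $X$.
- *Scan* a vertex $z$ not yet scanned for $a$, by adding $z$ and its neighbors in $G-a-b$ to $X$. This is allowed if $z$ is an outer vertex of $X$ with a route to a segment claimed for $a$, or if $z$ lies strictly between two vertices of $X$ on such a segment.

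A *crossing* is a pair of disjoint routes to the same segment, one from $X$ and one from $Y$. A route from $Y$ to a segment claimed for $a$ yields a crossing. Indeed, follow it until it first meets one of the two routes from $X$, if it does, and continue along that route. The same holds with $a$ and $b$ exchanged. It therefore suffices to show that no crossing ever appears.

Let $X_t,Y_t$ be the sets after step $t$. The *height* $h(x)$ of $x\in X$ is the least $t$ with $x\in X_t$. A path $R$ *respects* $x$ if

- $R$ avoids all outer vertices scanned for $a$ by step $h(x)$, and
- on each segment claimed for $a$ by step $h(x)$, the subpath spanned by the vertices of $X_{h(x)-1}$ is contained in $R$.

We define the same notions for $Y$. A path in $G-a-b$ is *good* if it contains $L\setminus\{e\}$, has ends $x\in X$ and $y\in Y$, and respects both. We show by induction that $X_t,Y_t$ admit neither a good path nor a crossing. For $t=0$, either would give an $L$-cycle. A claiming step changes neither set, so let step $t$ be a scan.

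*There is no good path.* Say that step $t$ scans $z$ for $a$. Let $R$ be a good path from $x$ to $y$. By induction $h(x)=t$.

If $z$ is outer, then $z\in X_{t-1}$ and $z\notin R$. Since there was no crossing before, $z\notin Y_{t-1}$, so $z$ has not been scanned for $b$. Thus $R+xz$ is good, a contradiction.

Otherwise $z$ is an inner vertex of the subpath $P'$ spanned by $X_{t-1}$ on a segment claimed for $a$, and $P'\subseteq R$. The end $x$ of $R$ is not on $P'$, because the ends of $P'$ lie in $X_{t-1}$. So $xz$ is an edge. Among the vertices of $X_{t-1}\cap P'$ that precede $z$ on $R$, choose $x'$ of least height. Add $xz$ to $R$, and delete the part between $x'$ and $z$. The new path has ends $x'$ and $y$. It respects $x'$ by the choice of $x'$, and it respects $y$ because the segment is not claimed for $b$. This is again a contradiction.

*There is no crossing.* By symmetry, say now that step $t$ is a scan for $b$, and suppose that it creates a crossing. Since $X_t=X_{t-1}$, there is no route from $X_t$ to a segment claimed for $b$. Hence routes from $X_t$ avoid the outer vertices scanned for $b$.

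If some segment claimed for $a$ has a route from $Y_t$, let $P$ be the one claimed first, say at step $t_0$. Otherwise let $P$ be the segment of the crossing, and put $t_0=t+1$. In both cases $P$ has a crossing between $X_{t_0-1}$ and $Y_t$. By the choice of $t_0$, its route from $Y_t$ avoids the outer vertices scanned for $a$ before step $t_0$.

Shorten the two routes so that they meet $X_{t_0-1}$ and $Y_t$, respectively, only in their first vertices. Then the first contains no outer vertex scanned for $a$ before step $t_0$, and the second contains none scanned for $b$. Add both routes to $C$, and delete the part of $P$ between their ends. The result is a good path, which we have just excluded. ∎

## 3 Missing at most one edge (proof of Theorem 1.4)

Let $c$ be the largest size of a set $S$ for which $G$ has an $S$-cycle, and put $c=1$ if there is none. We assume that $c\le k-2$ and derive a contradiction.

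A *scaling* at a terminal $s$ multiplies row and column $s$ by a nonzero scalar. A *shear* at $s$ adds a multiple of row $s'$ to row $s$, and the same multiple of column $s'$ to column $s$. A scaling multiplies $f_S$ by a nonzero scalar, and a shear leaves $f_S$ unchanged. To see the latter for $ss'\in S$, write
$$f_S(M)=\sum_{x,y}M_{sx}M_{s'y}\pi_{xy}.$$
Here $\pi$ does not involve $s$ or $s'$, and it is symmetric with zero diagonal. A shear adds a multiple of $\sum_{x,y} M_{s'x}M_{s'y}\pi_{xy}$, which vanishes in characteristic two.

A *state* consists of a weighting $A$, a set of *frozen* edges of $L$, and a matrix $M$ obtained from $M(A)$ by shears and scalings at ends of frozen edges. Scalings at other terminals are also available, as they can be absorbed into $A$. By Lemma 2.2, in every state
$$f_S(M)=0\qquad\text{whenever }|S|>c. \tag{2}$$

Suppose that $ss'$ is not frozen, and view rows $s$ and $s'$ as vectors indexed by $T\setminus\{s,s'\}$. Let $\Lambda_s$ be the space of all rows $s$ obtainable by changing the weights at $s$. Let $\Lambda_s^+$ be the span of $\Lambda_s$ and row $s'$. We may replace row $s$ by any vector of $\Lambda_s$. We may also replace it by any vector of $\Lambda_s^+$, at the price of freezing $ss'$. Entries outside row and column $s$ do not change.

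Call a weighting *regular* if, for $M=M(A)$, every terminal $s$ has $\dim\Lambda_s\ge k-1$ and $\dim\Lambda_s^+\ge k$. Operations at other edges act on these spaces by invertible maps. So the bounds hold at all unfrozen edges in every state with a regular weighting.

**Claim 3.1.** *Generic weightings are regular.*

*Proof.* Each bound asks for a nonzero minor, so it suffices to attain it once. By (F) and Lemma 2.3, generically $\dim\Lambda_s\ge k-1$ and $\dim(\Lambda_s+\Lambda_{s'})\ge k$. These spaces do not depend on the weights at $s'$. If $\dim\Lambda_s=k-1$, choose those weights so that row $s'$ lies outside $\Lambda_s$. ∎

Let $H$ be a set of disjoint admissible pairs. A *configuration for $H$* is a state with a regular weighting such that $|M_{st}|=1$ for $st\in H$, and $|M_{st}|<1$ for all other admissible pairs. A terminal is *covered* if it lies in a pair of $H$. If $L\cup H$ has a cycle whose edges in $L$ form the set $S$, then $f_S(M)$ has a unique largest term, so $|S|\le c$.

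There is a configuration for $H=\emptyset$: take a regular weighting and scale down all terminals. There is also one for the pairs of ends of the segments of any $S$-cycle. Give generic weights to the segments and the diagonal, and zero elsewhere. The nonzero admissible entries are then exactly those in $H$. Scale them to $1$, and perturb to a regular weighting. Neither construction freezes an edge.

We next extract a set of neighbors from a space of rows. A *pivot set* of a subspace $\Lambda\subseteq\mathbb K^U$, where $U\subseteq T$, is a set $D\subseteq U$ for which $\Lambda$ has a basis $(\lambda_x)_{x\in D}$ with
$$\lambda_x(x)=1,\qquad \lambda_x(z)=0\ \ (z\in D\setminus\{x\}),\qquad |\lambda_x(z)|<1\ \ (z\in U\setminus D).$$

**Claim 3.2.** *Given a configuration and finitely many such subspaces, there are scalings that preserve the configuration and after which every subspace has a pivot set. Their absolute values can be taken arbitrarily close to $1$.*

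*Proof.* Scale each terminal $x$ by $\tau_x$, where $|\tau_x|$ is close to $1$ and $\tau_x\tau_y=1$ for $xy\in H$. This preserves the configuration. For distinct $x,z$, these constraints do not fix the ratio $|\tau_z/\tau_x|$, so all such ratios can be made to avoid any finite set of values.

Thus, in a basis matrix of each subspace, we can ensure that nonzero maximal minors differing in one column have different absolute values. Let $D$ be the column set of a largest minor. Cramer's rule gives the required basis. ∎

We apply these scalings tacitly whenever we take pivot sets.

Let $s$ be uncovered, with $ss'$ not frozen. Suppose that $\lambda\in\Lambda_s^+$ has $\lambda(x)=1$ and $|\lambda(z)|<1$ for all $z\neq x$, except possibly at one uncovered terminal $t$. We *attach $s$ to $x$* as follows. Make $\lambda$ row $s$, and perturb the weights at $s$ to restore regularity. This is possible because the minors in question are polynomials in these weights and were nonzero before. Then scale down $t$ and the terminal formerly paired with $x$, if any. The result is a configuration in which $sx$ replaces the former pair at $x$. If $\lambda\in\Lambda_s$, no edge is frozen in the process.

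Attaching two terminals at once is more delicate, because we do not control the entry between them. Let $s,t$ be uncovered terminals on distinct unfrozen edges. Let $D_s$ be a pivot set of $\Lambda_s^+$ with coordinate $t$ deleted, and let $D_t$ be a pivot set of $\Lambda_t^+$ with coordinate $s$ deleted.

For distinct $x\in D_s$ and $y\in D_t$, form $H_{xy}$ from $H$ by removing the pairs at $x$ and $y$ and adding $sx$ and $ty$. The pair $(x,y)$ *wins* if $L\cup H_{xy}$ has a cycle through $s$ and $t$ with more than $c$ edges of $L$. The set of these edges is its *target*.

**Claim 3.3.** *There is $\delta\in\{0,1\}$ with $|D_s|,|D_t|\ge k-1+\delta$ such that the following holds. If $\delta=0$, no pair wins. If $\delta=1$, all winning pairs have the same target.*

*Proof.* For a set $S\supseteq\{ss',tt'\}$ with $|S|>c$, expand
$$f_S(M)=\beta_SM_{st}+\sum_{x\ne t,\ y\ne s}M_{sx}M_{ty}\pi^S_{xy},$$
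where the coefficients do not involve rows $s$ and $t$. Always $|\pi^S_{xy}|\le1$. For $x\in D_s$ and $y\in D_t$, equality holds exactly when $(x,y)$ wins with target $S$.

Replace rows $s$ and $t$, apart from their common entry, by the basis vectors for $x$ and $y$. Both replacements can be made, since each affects the other space only in the deleted coordinate. Let $\gamma_{xy}$ be the resulting value of $M_{st}$. It does not depend on $S$. By (2),
$$|\beta_S\gamma_{xy}|=1\ \text{ if }(x,y)\text{ wins with target }S,\qquad |\beta_S\gamma_{xy}|<1\ \text{ otherwise.} \tag{3}$$

Suppose that $\Lambda_s^+$ contains the unit vector at $t$, or $\Lambda_t^+$ contains the one at $s$. Then $M_{st}$ can be varied alone, so (2) gives $\beta_S=0$ for all $S$. By (3) no pair wins, and we take $\delta=0$.

Otherwise deleting the coordinates loses no dimension, and we take $\delta=1$. If $S$ is a target, then by (3) the pairs winning with target $S$ are exactly those that maximize $|\gamma_{xy}|$. As a pair determines its target, there is at most one target. ∎

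Call a configuration *tidy* if $L\cup H$ consists of a path $Q$ with at least two edges of $L$, at most one cycle, and isolated edges, and every frozen edge is an edge of $Q$ other than the first and the last. We always apply Claim 3.3 to the ends $s,t$ of $Q$.

A pivot of $s$ or $t$ on an isolated edge is *external*. Attaching to an external pivot gives a tidy configuration with a longer path and the same cycle.

**Claim 3.4.** *There is a tidy configuration without a cycle. If $c\ge2$, there is also one whose cycle has $c$ edges of $L$.*

*Proof.* Start from the configuration for $H=\emptyset$, or for an $S$-cycle with $|S|=c$. Take an isolated edge $ab$, and pivot sets $D_a,D_b$ of $\Lambda_a,\Lambda_b$. If some pivot is uncovered, attaching to it gives the desired configuration, with no frozen edge.

Otherwise we are in the second case, and $|D_a|+|D_b|\ge2k-2>2|H|$. So some $xy\in H$ has $x\in D_a$ and $y\in D_b$. Make the corresponding basis vectors rows $a$ and $b$. As $ab$ is not admissible, $f_{S\cup\{ab\}}$ then has a unique largest term, contradicting (2). ∎

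Consider a tidy configuration without a cycle. Write its path as $x_1y_1x_2y_2\dots x_py_p$, with $x_iy_i\in L$, $s=x_1$ and $t=y_p$. The pivots of $s$ among the $y_i$, and those of $t$ among the $x_i$, are called *closing*.

**Claim 3.5.** *Each of $s,t$ has at most $c-1$ closing pivots. If $p\ge c+2$, the numbers of closing and external pivots of $s$ and of $t$ sum to at least $2k-p-1$.*

*Proof.* If $y_i\in D_s$, then $i\ge2$, and attaching $s$ to $y_i$ closes a cycle with $i$ edges of $L$. Hence $i\le c$. The same argument applies to $t$.

The pivots that are neither closing nor external are counted by the sets
$$I=\{i:x_i\in D_s\}\quad\text{and}\quad J=\{j+1:y_j\in D_t\},$$
both contained in $\{2,\dots,p\}$. An element of $I\cap J$ gives a winning pair whose target has $p$ edges. An element of $I\cap(J+1)$ gives one whose target has $p-1>c$ edges.

By Claim 3.3, either $I\cap J=\emptyset$, or $\delta=1$ and $I\cap(J+1)=\emptyset$. In both cases $|I|+|J|\le p-1+\delta$. Subtracting this from $2(k-1+\delta)$ proves the claim. ∎

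**Claim 3.6.** *We have $2c\ge k$.*

*Proof.* Take a tidy configuration without a cycle and with $p$ maximum. It has no external pivots. If $p\ge c+2$, Claim 3.5 gives $2(c-1)\ge2k-p-1\ge k-1$. Otherwise $k-1\le|D_s|\le2p-3\le2c-1$. ∎

In particular $c\ge2$. Among the tidy configurations whose cycle $C$ has $c$ edges of $L$, choose one in which the number $q$ of edges of $L$ on $Q$ is maximum. Then $2\le q\le k-c\le c$. There are no external pivots, and each of $s,t$ has at most $2q-3$ pivots on $Q$. Since $k\ge c+q$,
$$|D_s\cap C|,\ |D_t\cap C|\ \ge\ c-q+2+\delta. \tag{4}$$
Write $C$ as $x_0y_0x_1y_1\dots x_{c-1}y_{c-1}$, with $x_iy_i\in L$ and indices in $\mathbb Z_c$.

**Claim 3.7.** *For one of the two orientations of $C$, no $y_j$ is a pivot of $s$ or $t$.*

*Proof.* Let $I=\{i:x_i\in D_s\}$ and $J=\{j+1:y_j\in D_t\}$. We first show that if both sets are nonempty, then
$$|I|+|J|\le c-q+1+\delta. \tag{5}$$
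The pair $(x_i,y_j)$ wins exactly when $i-(j+1)\in\{0,\dots,q-1\}$. Its target consists of the edges of $L$ on $Q$ and on the arc of $C$ from $x_i$ to $y_j$. We use the fact that adding an interval of $m$ residues to $J$ gives at least $\min(c,|J|+m-1)$ residues.

If no such pair wins, then $I$ avoids $J+\{0,\dots,q-1\}$, so $|I|+|J|\le c-q+1$. Otherwise $\delta=1$ and the target is unique.

- If the target contains all edges of $L$ on $C$, then $I$ avoids $J+\{1,\dots,q-1\}$, and (5) follows.
- If not, the target determines the winning pair $(x_i,y_j)$. Either $|I|=|J|=1$, and (5) holds since $q\le c$, or we can destroy this pair by deleting one element while keeping both sets nonempty. The first bound then gives (5).

The same inequality holds for the sets $I',J'$ defined by the reverse orientation. These count the remaining pivots of $s$ and $t$ on $C$. If $I$ and $J$ are both nonempty, then (4) and (5) show that $I'$ and $J'$ are nonempty too, and adding the two instances of (5) contradicts (4). So one of $I,J$ is empty, and likewise one of $I',J'$.

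By (4) we may choose the orientation with $I\ne\emptyset$. Then $J=\emptyset$, hence $J'\ne\emptyset$, and hence $I'=\emptyset$. ∎

By the definition of a pivot set, there is $\theta<1$ such that
$$|\lambda(z)|\le\theta\max_{x\in D_t}|\lambda(x)|\qquad\text{for all }\lambda\in\Lambda_t^+\text{ and }z\notin D_t\cup\{s,t,t'\}. \tag{6}$$
Attach $s$ to a pivot $x_i$ on $C$. We obtain a tidy configuration without a cycle. Its path has $p=c+q$ edges of $L$ and runs from $t$ through $Q$ and around $C$ to $y=y_{i-1}$.

The vectors of $\Lambda_t^+$ have changed only in the coordinates $s$ and $y$, neither of which lies in $D_t$. Take new pivot sets for the ends $t$ and $y$, with scalings close enough to $1$. By (6), every new pivot of $t$ lies in $D_t\cup\{s\}$. So $t$ has no external pivot, and by Claim 3.7 all its closing pivots lie on $Q$. There are at most $q-1$ of them.

The end $y$ has at most $c-1$ closing pivots and at most $2(k-p)$ external ones. The total is at most $2k-p-2$, contradicting Claim 3.5. This proves Theorem 1.4. ∎

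## 4 Inserting the last edge (proof of Theorem 1.2)

Suppose first that the labeling in Theorem 1.2 exists. Each segment of an $L$-cycle would join two of the $a_i$ or two of the $b_i$, so $k$ would be even. This proves one direction.

For the other, suppose that $G$ has no $L$-cycle. If $k=2$, then by (F) no single vertex meets all paths between the two edges, and Lemma 2.1 gives an $L$-cycle. So $k\ge3$.

Add edges to $G$ as long as this creates no $L$-cycle. Condition (F) is preserved, and it suffices to prove the conclusion for the larger graph. By Lemma 2.4, for every $e=ab\in L$ and $v\notin\{a,b\}$ we now have
$$\rho_e(N(a)\cup\{v\})=\rho_e(N(a))\quad\Longrightarrow\quad v\in N(a). \tag{7}$$

We call an $(L\setminus\{e\})$-cycle a *witness for $e$*. By Theorem 1.4 some edge has a witness.

**Lemma 4.1.** *Let $C$ be a witness for $e=ab$. Each of its segments $P$ is of one of three kinds.*

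- *Type $a$: the vertex $a$ has at least two neighbors on $P$, every route from $N(a)$ to $P$ ends in a neighbor of $a$, and there is no route from $N(b)$ to $P$.*
- *Type $b$: the same with $a$ and $b$ exchanged.*
- *Shared: a common neighbor $w$ of $a$ and $b$, the hub of $P$, lies on every route from $N(a)\cup N(b)$ to $P$. Either $w\in P$, or $w$ is outer and has two routes to $P$ that share only $w$.*

*Distinct shared segments have distinct hubs. The numbers of segments of type $a$ and of type $b$ are equal and positive.*

*Proof.* Apply Lemma 2.5. Let $\alpha$ and $\beta$ be the numbers of segments claimed for $a$ and for $b$. Let $\omega$ be the number of unclaimed segments $P$ that have a route from $X\cup Y$. For each of these, some vertex lies on all such routes. Let $w_P$ be the last such vertex on one fixed route. If $w_P$ is outer, then by Lemma 2.1 it has two routes to $P$ that share only $w_P$.

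Let $X^\partial$ consist of the vertices $w_P$, together with the first and last vertices of $X$ on each segment claimed for $a$. Define $Y^\partial$ likewise.

We check that $X^\partial$ meets every path in $G-a-b$ from $X$ to a terminal. Let $v$ be the last vertex of the path in $X$, and follow the path from $v$ until it reaches $C$. This is a route to some segment $P$, which is not claimed for $b$. If $P$ is unclaimed, the route contains $w_P$. If $P$ is claimed for $a$, the route lies in $X$, so $v\in P$. Then $v\in X^\partial$, since otherwise $v$ is not a terminal and its successor on the path lies in $X$.

The same holds for $Y^\partial$, so (F) gives
$$k-1\le|X^\partial|\le2\alpha+\omega,\qquad k-1\le|Y^\partial|\le2\beta+\omega.$$
Since $\alpha+\beta+\omega\le k-1$, equality holds throughout. Thus $\alpha=\beta$, every unclaimed segment has a vertex $w_P$, and these vertices are distinct. By (7), we have $X\cup X^\partial\subseteq N(a)$ and $Y\cup Y^\partial\subseteq N(b)$. This gives the three kinds. Finally, (F) gives $|X^\partial\cup Y^\partial|\ge k$, so $\alpha>0$. ∎

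We record two consequences. First, the kind of a segment is determined by the numbers of neighbors of $a$ and $b$ on it. If we replace one segment by another path with the same ends, the other segments keep their kinds. So does the replaced one, because the two types are equally frequent.

Second, define the *extension* of a segment by adding the two routes if the segment has an outer hub, and adding nothing otherwise. Extensions of distinct segments are disjoint. Indeed, suppose that routes $R$ from the hub $w$ to $P$, and $R'$ from the hub $w'$ to $P'$, intersect. Follow $R'$ to the last vertex of $R$ that lies on $R'$, and continue along $R$. This route to $P$ contains $w$, so $w\in R'$. The part of $R'$ from $w$ onwards is then a route to $P'$ avoiding $w'$, which is impossible.

Consequently, rerouting the shared segments through their hubs turns any witness into a *full* witness, one that contains all its hubs.

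We now compare witnesses for different edges. Let $C$ be a full witness for $e=ab$. Orient it, and let its segments be $P_1,\dots,P_{k-1}$ in cyclic order, where $P_j$ runs from $x_j$ to $y_j$. Suppose that $a$ has a neighbor on $P_i-y_i$ and $b$ has a neighbor on $P_{i+1}-x_{i+1}$, possibly after exchanging the names $a$ and $b$. Put
$$a^*=y_i,\qquad b^*=x_{i+1},\qquad e^*=a^*b^*.$$
Let $P_i^*$ follow $P_i$ from $x_i$ to the first neighbor of $a$, and then go to $a$. Let $P_{i+1}^*$ go from $b$ to its last neighbor on $P_{i+1}$, and then follow $P_{i+1}$ to $y_{i+1}$. Replacing $P_i,e^*,P_{i+1}$ by $P_i^*,e,P_{i+1}^*$ gives a witness $C^*$ for $e^*$. We call this the *swap at $i$*.

The unused part of $P_i$ gives a route from $N(a^*)$ to $P_i^*$ that ends at the first neighbor of $a$. So $P_i^*$ has type $a^*$ or is shared, and in the latter case its hub is not $a$. The corresponding statement holds for $P_{i+1}^*$.

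The remaining segments are *common* to $C$ and $C^*$. For a common segment $P$ and $s\in\{a,b,a^*,b^*\}$, let $N_P(s)$ be the set of neighbors of $s$ on $P$. There is one exception: if $P$ has an outer hub in $C^*$, we let $N_P(a^*)=N_P(b^*)$ consist of the ends of its two routes. Write $s\preceq t$ if, on every common segment $P$, no vertex of $N_P(t)$ strictly precedes a vertex of $N_P(s)$.

**Lemma 4.2.** *Every swap satisfies the following.*

1. *$a^*\preceq b$ and $a\preceq b^*$.*
2. *If $P_i$ is shared, then $a^*\preceq a$. If moreover $P_{i+1}^*$ is shared, then $b^*\preceq a$.*
3. *If $P_i^*$ is shared, then $a\preceq a^*$. If moreover $P_{i+1}$ is shared, then $b\preceq a^*$.*

*Proof.* Say that $t\in\{a,b,a^*,b^*\}$ *reaches $x_i$* if it has a path to $x_i$ whose other vertices lie in the extension of $P_i^*$ and differ from $a$. The vertices $a$ and $a^*$ always reach $x_i$. So does $b$ if $P_i$ is shared, and so does $b^*$ if $P_i^*$ is shared.

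In the corresponding sense, $b$ and $b^*$ always reach $y_{i+1}$. So does $a$ if $P_{i+1}$ is shared, and so does $a^*$ if $P_{i+1}^*$ is shared.

Suppose that $s$ reaches $y_{i+1}$ and $t$ reaches $x_i$, where one of $s,t$ is an end of $e$ and the other is an end of $e^*$. We obtain a path from $s'$ to $t'$ that contains $L$ and traverses all common segments forwards. Suppose that $v\in N_P(t')$ strictly precedes $v'\in N_P(s')$. Delete the part of $P$ between them, and join $t'$ to $v$ and $s'$ to $v'$, using the extension of $P$ if necessary. Since the extensions in $C^*$ are disjoint, this is an $L$-cycle.

Hence $s'\preceq t'$. All six relations are instances of this. ∎

Note that if $s\preceq t\preceq s$ and $|N_P(s)|\ge2$, then $N_P(t)=\emptyset$. We write $\alpha$ for the number of segments of type $a$ in $C$, and $\alpha^*$ for the number of type $a^*$ in $C^*$.

**Lemma 4.3.** *No witness has a shared segment.*

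*Proof.* We first show that a shared segment cannot stay shared in a swap, and deduce that it can be shortened to an edge.

**Claim 4.4.** *In a swap, $P_i$ and $P_i^*$ are not both shared.*

*Proof.* Otherwise $a\preceq a^*\preceq a$, and all segments of type $a$ or $a^*$ are common. So every segment of type $a$ in $C$ has type $b^*$ in $C^*$. Likewise, as $C$ is full, every segment of type $a^*$ in $C^*$ has type $b$ in $C$. Segments of both sorts exist.

If $P_{i+1}^*$ were shared, then $a\preceq b^*\preceq a$ would exclude the first sort. So $P_{i+1}^*$ is a further segment of type $b^*$, and $\alpha^*\ge\alpha+1$. If $P_{i+1}$ were shared, then $b\preceq a^*\preceq b$ would exclude the second sort. So $\alpha\ge\alpha^*+1$, a contradiction. ∎

**Claim 4.5.** *In every witness, no hub is a terminal, and the two ends of a shared segment are adjacent to each other and to its hub.*

*Proof.* We may assume that the witness is full. Suppose that there is a swap at $i$ and that $P_i$ is shared, with hub $w$. By Claim 4.4, $P_i^*$ has type $a^*$. The vertex $a^*=y_i$ is not adjacent to $a$, because $w$ is the only neighbor of $a$ on $P_i$. So Lemma 4.1 gives:

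$(*)$ $y_i$ is adjacent to $w$ and to an earlier vertex of $P_i$.

Suppose that some $P_i$ has hub $x_i$. By $(*)$ there is no swap at $i$, so neither $a$ nor $b$ has a neighbor on $P_{i+1}-x_{i+1}$. Then $P_{i+1}$ has hub $x_{i+1}$. Continuing, we find that all segments are shared, contrary to Lemma 4.1. By reversing the orientation, no $y_i$ is a hub either.

Hence a swap is possible at both ends of every shared segment $P_i$. By $(*)$, its hub $w$ is adjacent to $x_i$ and $y_i$. Replace $P_i$ by $x_iwy_i$ and apply $(*)$ again. This shows that $x_i$ and $y_i$ are adjacent. ∎

Now suppose that a witness $C$ for $e$ has a shared segment. By Claim 4.5 we may assume that $C$ is full and that each shared segment consists of its two ends and its hub. Choose $i$ so that $P_i$ is shared and $P_{i+1}$ is not. Say that $P_{i+1}$ has type $b$, and swap at $i$. By Claim 4.4, $P_i^*$ has type $a^*$.

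Suppose that $C$ has a second shared segment $P=xwy$. Replacing $P$ by the edge $xy$ gives a witness in which $w$ is outer. Lemma 4.1, applied to $P_i$ and $P_{i+1}$ in this witness, shows that $w$ is adjacent to neither $a^*$ nor $b^*$. On the other hand, Lemma 4.2(1) gives $N_P(a^*)\subseteq\{x,w\}$ and $N_P(b^*)\subseteq\{w,y\}$. Whichever kind $P$ has in $C^*$, this makes $w$ a neighbor of $a^*$ or $b^*$, a contradiction.

So $C$ has exactly one shared segment, and $k-1=2\alpha+1$. It follows that $C^*$ has a shared segment too, and that $\alpha^*\le\alpha$.

If $P_{i+1}^*$ is shared, then $a\preceq b^*\preceq a$, so all $\alpha$ segments of type $a$ have type $a^*$. Together with $P_i^*$ this gives $\alpha^*>\alpha$, which is false.

Hence some common segment $P$ is shared in $C^*$. It is not shared in $C$. By Claim 4.5 its ends $x,y$ are adjacent. Replace $P$ by the edge $xy$ in both witnesses, which changes no kinds. Now $N_P(a)$ or $N_P(b)$ equals $\{x,y\}$. The hub of $P$ in $C^*$ is not a terminal, so it is outer, and $N_P(a^*)=\{x,y\}$. This contradicts $a^*\preceq a$ or $a^*\preceq b$, and Lemma 4.3 follows. ∎

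Thus $k=2\alpha+1$ is odd, and every witness is full. Call $i$ an *$ab$-boundary* of $C$ if $P_i$ has type $a$ and $P_{i+1}$ has type $b$. Define $ba$-boundaries similarly. A swap is possible at every boundary.

**Lemma 4.6.** *Let $i$ be an $ab$-boundary of $C$. Then $y_i\in N(a)$ and $x_{i+1}\in N(b)$. In the swap at $i$, segments of type $a$ get type $a^*$, and segments of type $b$ get type $b^*$.*

*Proof.* By Lemma 4.3, $P_i^*$ has type $a^*$ and $P_{i+1}^*$ has type $b^*$. Consider the second neighbor of $a$ on $P_i$. If it is not $y_i$, it yields a route from $N(a^*)$ to $P_i^*$ that ends at $a$. In either case $a$ is adjacent to $a^*=y_i$, by Lemma 4.1. Similarly $b$ is adjacent to $x_{i+1}$.

Next, the $ab$-boundaries of $C$ are exactly the $a^*b^*$-boundaries of $C^*$. Let $j\ne i$ be an $ab$-boundary. Then $P_j$ and $P_{j+1}$ are common, $y_j\in N(a)$, and $x_{j+1}\in N(b)$. By Lemma 4.2(1), $b^*$ has at most one neighbor on $P_j$, and $a^*$ has at most one on $P_{j+1}$. So $j$ is an $a^*b^*$-boundary. The converse follows in the same way from $y_j\in N(a^*)$ and $x_{j+1}\in N(b^*)$.

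List the segments starting at $i+1$. These boundaries divide the list into *periods*. In each period, and in both witnesses, a nonempty run of type $b$ (or $b^*$) is followed by a nonempty run of type $a$ (or $a^*$).

Suppose that the two sequences of types differ. Since both are balanced, they differ in at least two periods, and hence in a period other than the first. Swapping $C^*$ at $i$ gives a witness for $e$ with the same types as $C$. So, exchanging the roles of $e$ and $e^*$ if necessary, we may assume that the first run of this period is longer in $C^*$.

Let $j$ be the last index of that run, so that $P_j$ has type $a$ in $C$ and type $b^*$ in $C^*$. Let $P$ be the last segment of type $b^*$ in the first period of $C^*$. Both $P$ and $P_j$ are followed by $b^*a^*$-boundaries. As shown above, the swap of $C^*$ at $j$ preserves such boundaries. So $y_j$ has two neighbors on $P$, and so does $b^*$.

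Follow $C^*$ from $b$ to the first neighbor of $a$ on $P_j$, and close up through $a$ and $e$. This cycle contains $P$. Next follow $C^*$ from $y_j$ to the first neighbor of $a^*$ on $P_i^*$, and continue to $a^*$ and $b^*$. This path is disjoint from the cycle and contains the remaining edges of $L$. Its ends $y_j$ and $b^*$ have distinct neighbors on $P$. Inserting it between them gives an $L$-cycle, a contradiction. ∎

It remains to show that the two types are separated from each other.

**Lemma 4.7.** *Let $R$ be a path in $G-L$ from a segment of type $a$ to a segment of type $b$, all of whose inner vertices are outer. Then the ends of $R$ are the ends of an edge of $L$.*

*Proof.* Let $R$ join $z\in P_m$, of type $a$, to $z'\in P_l$, of type $b$. Let $p<p'$ be the first and last neighbors of $a$ on $P_m$, and let $r<r'$ be those of $b$ on $P_l$.

If $p<z$ and $r<z'$, delete the parts of $C$ between $p$ and $z$ and between $r$ and $z'$. Adding $R$ and the path $p\,a\,b\,r$ gives an $L$-cycle. Similarly we cannot have both $z<p'$ and $z'<r'$. After reversing the orientation if necessary, we thus have $z\le p$ and $z'\ge r'$.

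Let $P_{h+1},\dots,P_i$ be the maximal run of type $a$ that contains $P_m$.

Suppose first that $m=h+1$. By Lemma 4.6, $z=p=x_{h+1}$. If $l=h$, then also $z'=r'=y_h$, and we are done. Otherwise swap at $h$. The segment $P_l$ gets type $y_h$, but $R-z$ is a route to it from $N(x_{h+1})$. This contradicts Lemma 4.1.

Now suppose that $m\ne h+1$. Let $C_1$ be the cycle formed by $R$ and the arc of $C$ from $z'$ to $z$. Let $C_2$ be the cycle formed by the arc from $p'$ to $r$ and the path $r\,b\,a\,p'$. These cycles are disjoint and together contain $L$. Moreover, $P_{h+1}$ is a segment of $C_1$.

Let $P$ be the segment of $C_2$ that ends at $y_i$. It is $P_i$ if $m\ne i$, and it is the edge $ay_i$ if $m=i$. In both cases Lemma 4.6, applied at $h$, shows that $x_{h+1}$ has a neighbor $v$ on $P-y_i$. Applied at $i$, it shows that $y_i$ has a neighbor $v'$ on $P_{h+1}-x_{h+1}$.

Delete the part of $C_1$ between $x_{h+1}$ and $v'$, and the part of $C_2$ between $v$ and $y_i$. The edges $x_{h+1}v$ and $v'y_i$ join the two resulting paths into an $L$-cycle, a contradiction. ∎

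Let $V_a$ consist of $a$ and the vertices of the segments of type $a$, and define $V_b$ likewise. Each of these sets contains $2\alpha+1=k$ terminals.

Every path in $G-L$ from $V_a$ to $V_b$ has a subpath between these sets whose inner vertices are outer. By Lemmas 4.1 and 4.7, this subpath joins the two ends of an edge of $L$. Hence a path of $G-L$ without inner terminals can join a terminal of $V_a$ to a terminal of $V_b$ only if the two are partners.

Finally, suppose that an edge $ss'\in L$ has both ends in $V_a$. Only $k-2$ other terminals lie in $V_a$. By (F), some path of $G-L$ without inner terminals then joins $s$ to a terminal of $V_b$, which we have just excluded. The same argument applies to $V_b$. So every edge of $L$ has one end $a_i\in V_a$ and one end $b_i\in V_b$. This is the required labeling, and Theorem 1.2 is proved. ∎

## 5 Remarks and open questions

We proved the Lovász–Woodall conjecture by treating it as a problem at Dirac's bound on the terminals. Linear algebra enters only through Lemma 2.4 and Theorem 1.4. Combinatorial proofs of these two statements would be of interest. We have also not analyzed how efficiently the cycle can be constructed.

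Theorem 1.1 makes the existence of the cycle easy to decide in $k$-connected graphs. Hamiltonicity remains tractable slightly below Dirac's bound [13], even if a few vertices have arbitrarily small degree [9]. We expect a similar behavior here.

**Conjecture 5.1.** *There is a function $g$ such that, given $k$ independent edges in a $(k-r)$-connected graph on $n$ vertices, one can decide in time $g(r)\cdot n^{O(1)}$ whether they lie on a common cycle.*

A first step would be to classify the obstructions that appear when the last inequality of (F) is dropped. The example at the end of Section 1.1 is one of them.
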